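\documentclass[a4paper,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\gf}{\mathfrak g}
\newcommand{\hf}{\mathfrak h}
\newcommand{\mf}{\mathfrak m}
\newcommand{\df}{\mathfrak d}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Vc}{\mathcal V}
\newcommand{\bv}{\mathbf v}
\newcommand{\bM}{\mathbf M}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}

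\begin{document}
\title[Self-gravitating massive charged fields]{Nonlinear stability of Minkowski spacetime for massive charged fields and broken gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Minkowski spacetime is globally nonlinearly stable for the Einstein--Yang--Mills--Higgs equations in dimension $1+3$, provided that the Higgs vacuum is non-degenerate, the unbroken symmetry is abelian, and the massless scalars are neutral. This covers the Einstein--Maxwell equations coupled to a massive charged scalar field, and the bosonic electroweak model coupled to gravity. The data are small and asymptotically flat, have no symmetry, and may carry nonzero mass and total charge. Normal coordinates around the manifold of vacua turn the equations into a wave--Klein--Gordon system, which we solve below Euclidean-hyperboloidal slices. The derivatives lost in the sharp decay estimates are recovered by interpolation on the Poincar\'e group.
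\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and objective}
Let $G$ be a compact Lie group whose Lie algebra $\gf$ carries an invariant inner product. Let $G$ act orthogonally on $\RR^d$, and let $U\geq0$ be a smooth invariant function on $\RR^d$. The Einstein--Yang--Mills--Higgs equations for a Lorentzian metric $g$, a $\gf$-valued one-form $A$ with curvature $F$, and an $\RR^d$-valued field $\phi$ are
\begin{equation}\label{EYMH}
\begin{aligned}
R_{\mu\nu}&=F_{\mu\lambda}\cdot F_\nu{}^\lambda-\tfrac14g_{\mu\nu}F_{\alpha\beta}\cdot F^{\alpha\beta}+D_\mu\phi\cdot D_\nu\phi+U(\phi)g_{\mu\nu},\\
D^\mu F_{\mu\nu}&=j(\phi,D_\nu\phi),\qquad\qquad D^\mu D_\mu\phi=\nabla U(\phi).
\end{aligned}
\end{equation}
Here $D=\nabla+A$, and $j(\phi,\phi')\cdot X=X\phi\cdot\phi'$ for $X\in\gf$. Each zero $\phi_0$ of $U$ gives the solution $(\eta,0,\phi_0)$, where $\eta$ is the Minkowski metric of $\RR^{1+3}$. Is this solution stable?

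Without matter the answer is due to Christodoulou and Klainerman \cite{CK}, and a proof in wave coordinates to Lindblad and Rodnianski \cite{LR}. A Maxwell field was added in \cite{BZ,Lo}, and a \emph{massless} charged scalar by Kauffman and Lindblad \cite{KL}. A massive but \emph{neutral} scalar was treated by LeFloch and Ma \cite{LM1,LM2}, Wang \cite{Wa}, and Ionescu and Pausader \cite{IP}; see \cite{LMZ} for a massive Dirac field. Massive charged fields have been studied on a \emph{fixed} Minkowski background \cite{Ps,KWY,FWY}, as has the abelian Higgs mechanism \cite{DLW}. Related couplings, with zero total charge, occur in the Kaluza--Klein problem solved in \cite{HSW}. For massless Yang--Mills fields coupled to gravity there are results for hyperboloidal data \cite{Fr} and in exterior regions \cite{MY,Gh}. We refer to \cite{Sh} for a survey.

To our knowledge, the stability problem for \eqref{EYMH} has remained open whenever a massive field carries charge, already for $G=U(1)$ and $U=\frac12|\phi|^2$. In this article we solve it for that system, and for a class of spontaneously broken theories with arbitrary compact gauge group.

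\subsection{Notation and main result}
We call $\Vc=U^{-1}(0)$ the set of vacua, and $\hf=\{X\in\gf:X\phi_0=0\}$ the unbroken algebra.

\begin{definition}\label{def-adm}
A vacuum $\phi_0$ is \emph{admissible} if:
\begin{enumerate}
\item near $\phi_0$, the set $\Vc$ is a submanifold and $\ker U''=T\Vc$;
\item $\hf$ is abelian;
\item $\hf$ acts trivially on $\Nc:=T_{\phi_0}\Vc\cap(\gf\phi_0)^\perp$.
\end{enumerate}
\end{definition}

The space $\Nc$ describes the massless scalars. It is zero when $\Vc$ is a single orbit.

\begin{theorem}[Main result, informal version]
Let $\phi_0$ be admissible. Small asymptotically flat perturbations of the data of $(\eta,0,\phi_0)$, possibly with nonzero mass and total charge, give future causally geodesically complete solutions of \eqref{EYMH} which converge to $(\eta,0,\phi_0)$. The massive fields decay at the linear rate $t^{-3/2}$.
\end{theorem}

The precise statement is Theorem \ref{main}. No relation among the masses and charges is required. An unbroken non-abelian symmetry, and in particular the pure Einstein--Yang--Mills system, is not covered.

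\subsection{Main difficulties and strategy of proof}
Our starting point is the method of Duan, Ma and Zhang \cite{DMZ} for totally geodesic wave maps, which builds on \cite{AC}. They expand the unknown in normal coordinates around a submanifold of the target, so that the tangential part solves a wave equation and the normal part solves Klein--Gordon equations. They treat non-compactly supported data with the Euclidean-hyperboloidal slices of \cite{LM2}, and with a weighted spacetime integral which controls the massive field itself (see also \cite{Al,Do}). We apply this scheme to the manifold of vacua modulo gauge. We obtain massless unknowns $w$ and massive unknowns $v$, and the wave equations contain no product $wv$.

The first difficulty is a borderline feedback. The mass and the charge make $w$ decay like $t^{-1}$ at best, which perturbs $v$ at a non-integrable rate. In turn $v$ creates sources of size $t^{-3}$ for $w$, which is again critical. We let the bounds grow with the number of Lorentz fields applied, as in \cite{LM1}. We estimate $v$ along rays, following Klainerman \cite{Kl}; the electromagnetic term is skew-symmetric there and drops out. Near the light cone we use the weak null structure of \cite{LR} and a logarithmically corrected optical function, as in \cite{Li}.

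The second difficulty is that these sharp estimates lose derivatives. The proofs in \cite{LM1,HSW} deal with this through several levels of energy estimates. We use only one, in a loop of three steps.
\begin{enumerate}
\item Decay with a small loss $t^\theta$, for $n+10$ derivatives, implies sharp decay for $n$ derivatives.
\item Sharp decay for $n$ derivatives implies an energy bound for $2n-4$ derivatives.
\item Interpolation between these two bounds returns the hypothesis of (1) in improved form, if $n$ is large.
\end{enumerate}
Interpolation against a weak high-order bound is a familiar device. Here the derivatives are Poincar\'e fields, so it has to be done on the group, and the domain must be stable under small boosts. This is why the domain is bounded by a hyperboloid inside the light cone. The energies themselves are taken on flat slices.

\subsection{Organization of the article}
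Part 1 constructs the coordinates, derives the reduced system and gives examples. Part 2 collects linear estimates. Part 3 carries out the bootstrap. Geodesic completeness is proved in the Appendix.

\subsection{Conventions}
The signature is $(-,+,+,+)$ and $\Box=-\del_t^2+\Delta$. Outside \eqref{EYMH} and \eqref{YMred}, indices are raised with $\eta$. The norm $|\cdot|$ is the Euclidean norm of the Cartesian components. We work in $\{t\geq1\}$ and put
\begin{gather*}
r=|x|,\qquad \hat x=x/r,\qquad\tau=t+r,\qquad\rho=1+|t-r|,\\
\ell=dt-dr,\qquad L=\del_t+\del_r,\qquad\delb_i=\del_i+\hat x_i\del_t .
\end{gather*}
Thus $\del f=\ell\otimes\del_tf+O(|\delb f|)$. We take for granted the local existence and continuation theory of quasilinear wave systems \cite{CB}.

\part{Geometric aspects of the vacuum}
\section{Normal coordinates around the manifold of vacua}
Let $\phi_0$ be admissible and let $\mf=\hf^\perp\subset\gf$. Since $\gf\phi_0\subset T_{\phi_0}\Vc$, the manifold $\Vc$ meets the affine space $\phi_0+(\gf\phi_0)^\perp$ transversally. Near $\phi_0$ the intersection is a graph over $\Nc$, which we write as
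\[
\Phi(\psi)=\phi_0+\psi+O(|\psi|^2),\qquad\psi\in\Nc .
\]
The group $\exp\hf$ preserves this graph, commutes with the projection onto $\Nc$, and is trivial on $\Nc$. Therefore
\begin{equation}\label{neutral}
\hf\,\Phi(\psi)=0 .
\end{equation}
Define $K_\psi:\mf\to\RR^d$ by $K_\psi X=X\Phi(\psi)$. For small $\psi$ this map is injective, and by \eqref{neutral} it is $\hf$-equivariant.

\begin{lemma}\label{lem-coord}
Let $S_\psi=U''(\Phi(\psi))+K_\psi K_\psi^*$. There is a smooth family of $\hf$-equivariant isometries $\Theta_\psi$ from $\Nc^\perp$ onto the range of $S_\psi$, with $\Theta_0=\mathrm{id}$, such that
\begin{equation}\label{coord}
\phi=\Phi(\psi)+\Theta_\psi\xi,\qquad(\psi,\xi)\in\Nc\times\Nc^\perp,
\end{equation}
defines coordinates near $\phi_0$. The matrices $K_\psi^*K_\psi$ and $\Theta_\psi^*S_\psi\Theta_\psi$ are symmetric and positive definite.
\end{lemma}
\begin{proof}
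The matrix $S_\psi$ is non-negative. Its kernel is the orthogonal complement of $K_\psi\mf$ in $T_{\Phi(\psi)}\Vc$. This kernel has constant dimension and equals $\Nc$ at $\psi=0$. Let $\Theta_\psi$ be the isometric factor in the polar decomposition of the orthogonal projection of $\Nc^\perp$ onto the range of $S_\psi$. All these objects commute with $\hf$. The differential of \eqref{coord} at the origin is the identity.
\end{proof}

\section{Formulation as a wave--Klein--Gordon system}
\subsection{The reduced system}
Write $g=\eta+h$, $g^{-1}=\eta^{-1}+H$, and $A=a+W$ with $a$ valued in $\hf$ and $W$ in $\mf$. The massless and the massive unknowns are
\[
w=(h,a,\psi),\qquad v=(W,\xi),\qquad\text{and we set }\bv=(v,\del v).
\]
Let $\Dc_\mu=\del_\mu+a_\mu$ act on Cartesian components. We impose wave coordinates and a variant of the gauge of 't~Hooft \cite{tH}:
\begin{equation}\label{gauge}
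\Gamma^\lambda:=g^{\alpha\beta}\Gamma^\lambda_{\alpha\beta}=0,\qquad
\Lambda:=g^{\alpha\beta}\Dc_\alpha A_\beta+K_\psi^*\Theta_\psi\xi=0 .
\end{equation}
The $\hf$-component of the second condition is $g^{\alpha\beta}\del_\alpha a_\beta=0$.

We denote by $\Oc(f_1\cdots f_j)$ a sum of products of components of $f_1,\dots,f_j$, with coefficients that are smooth functions of $(w,\del w,\bv)$. The symbol $\Qc_0(\del f,\del f')$ denotes a constant combination of the null forms $\del^\mu f\,\del_\mu f'$. Finally,
\[
B(\del h,\del A)_\nu=(\del^\alpha A^\beta-\del^\beta A^\alpha)\del_\alpha h_{\beta\nu}+\del_\nu h^{\alpha\beta}\del_\alpha A_\beta .
\]

\begin{proposition}
In the gauge \eqref{gauge}, the equations \eqref{EYMH} become
\begin{align}
&g^{\alpha\beta}\del_\alpha\del_\beta w=\Qc(\del w,\del w)+\Qc_0(\del\psi,\del\xi)+\Oc(v\,\del w)+\Oc(\bv\,\bv)+\Oc\big(w\,\del w\,(\del w,\bv)\big),\label{W}\\
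&\begin{aligned}
&g^{\alpha\beta}\del_\alpha\del_\beta v+2g^{\alpha\beta}a_\alpha\del_\beta v-\bM(\psi)v\\
&\qquad=B(\del h,\del W)+\Oc\big(\del\psi\,(\psi,\del\psi,\del v)\big)+\Oc(v\,\del w)+\Oc(\bv\,\bv)+\Oc\big(w\,(w,\del w)\,\bv\big).
\end{aligned}\label{V}
\end{align}
Here $\bM(\psi)=K_\psi^*K_\psi\oplus\Theta_\psi^*S_\psi\Theta_\psi$, and $a_\alpha$ acts skew-symmetrically. With $f=da$, the components of the quadratic form $\Qc$ are
\begin{align*}
\Qc^h_{\mu\nu}={}&\del_\nu h^{\alpha\beta}\del_\alpha h_{\beta\mu}+\del_\mu h^{\alpha\beta}\del_\alpha h_{\beta\nu}-\tfrac12\del_\mu h^{\alpha\beta}\del_\nu h_{\alpha\beta}+\del^\alpha h_\mu{}^\beta\del_\alpha h_{\nu\beta}-\del^\alpha h_\mu{}^\beta\del_\beta h_{\nu\alpha}\\
&-2f_{\mu\lambda}\cdot f_\nu{}^\lambda+\tfrac12\eta_{\mu\nu}f_{\alpha\beta}\cdot f^{\alpha\beta}-2\del_\mu\psi\cdot\del_\nu\psi,\\
\Qc^a={}&B(\del h,\del a),\qquad\qquad\Qc^\psi=\Qc_0(\del\psi,\del\psi).
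\end{align*}
\end{proposition}
\begin{proof}
Let $\tilde\xi=\Theta_\psi\xi$. Since $\hf$ is abelian and \eqref{neutral} holds,
\[
F_{\mu\nu}=f_{\mu\nu}+\Dc_\mu W_\nu-\Dc_\nu W_\mu+[W_\mu,W_\nu],\qquad
D_\mu\phi=\Phi'\del_\mu\psi+\Dc_\mu\tilde\xi+K_\psi W_\mu+W_\mu\tilde\xi .
\]

\emph{Einstein equations.} In wave coordinates, $-2R_{\mu\nu}$ equals $g^{\alpha\beta}\del_\alpha\del_\beta h_{\mu\nu}$ minus the first line of $\Qc^h_{\mu\nu}$, up to $\Oc(h\,\del h\,\del h)$. We have $U(\phi)=\Oc(\xi\,\xi)$. The matter source has no quadratic term $\del w\,\del v$, because $\hf\perp\mf$ and $\psi\perp\xi$. This gives the equation for $h$.

\emph{Yang--Mills equations.} When $\Gamma=0$,
\[
D^\mu F_{\mu\nu}=g^{\alpha\beta}(\del_\alpha F_{\beta\nu}+[A_\alpha,F_{\beta\nu}])-g^{\alpha\lambda}g^{\beta\mu}F_{\lambda\mu}\del_\alpha g_{\beta\nu}.
\]
We commute $\Dc_\alpha$ with $\Dc_\nu$ and use $\Lambda=0$. This produces $K_\psi^*\Dc_\nu\tilde\xi+\Oc(\xi\,\del\psi)$. The same leading term occurs in $j(\Phi,D_\nu\phi)=K_\psi^*D_\nu\phi$, and the two cancel. What remains is
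\begin{equation}\label{YMred}
\begin{aligned}
g^{\alpha\beta}\Dc_\alpha\Dc_\beta A_\nu-K_\psi^*K_\psi W_\nu={}&F^{\alpha\beta}\del_\alpha g_{\beta\nu}-\del_\nu g^{\alpha\beta}\Dc_\alpha A_\beta\\
&+K_\psi^*\Phi'\del_\nu\psi+\Oc(v\,\del w)+\Oc(\bv\,\bv).
\end{aligned}
\end{equation}
The matrix $K_\psi^*\Phi'(\psi)$ takes values in $\mf$ and vanishes at $\psi=0$. Projecting onto $\hf$ and $\mf$ gives the equations for $a$ and $W$.

\emph{Higgs equation.} We use $\Lambda=0$ in the term $K_\psi g^{\alpha\beta}\Dc_\alpha W_\beta$, and the expansion $\nabla U(\phi)=U''(\Phi)\tilde\xi+\Oc(\xi\,\xi)$. Then
\begin{multline*}
(\Phi'+\Theta'\xi)\,g^{\alpha\beta}\del_\alpha\del_\beta\psi+\Theta_\psi\big(g^{\alpha\beta}\Dc_\alpha\Dc_\beta\xi-\Theta_\psi^*S_\psi\Theta_\psi\xi\big)\\
=-g^{\alpha\beta}\big(\Phi''(\del_\alpha\psi,\del_\beta\psi)+2\Theta'(\del_\alpha\psi)\del_\beta\xi\big)+\Oc(v\,\del w)+\Oc(\bv\,\bv).
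\end{multline*}
It remains to invert the matrix $(\Phi'+\Theta'\xi,\Theta_\psi)$, which is close to the identity.
\end{proof}

Conversely, a solution of \eqref{W}--\eqref{V} solves the three equations \eqref{EYMH} up to the errors $\nabla_{(\mu}\Gamma_{\nu)}$, $-\Dc_\nu\Lambda$ and $0$, modulo terms linear in $(\Gamma,\Lambda)$. The contracted Bianchi identity and the identity $D^\mu D^\nu F_{\mu\nu}=0$ then give a homogeneous linear wave system for $(\Gamma,\Lambda)$. If \eqref{gauge} and the constraint equations hold at $t=1$, the Cauchy data of this system vanish. So \eqref{gauge} and \eqref{EYMH} hold throughout.

\subsection{Key structure of the quadratic terms}
Define
\[
\beta(\del w)=\big(\del^\mu h_{\mu\nu}-\tfrac12\del_\nu\tr h,\ \del^\mu a_\mu\big),\qquad\df(\del w)=|\delb w|+|\beta(\del w)|.
\]
By \eqref{gauge},
\begin{equation}\label{beta}
\beta(\del w)=\Oc(w\,\del w).
\end{equation}
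At a point with $r>0$ we regard $\df$ as a seminorm on the possible values $T$ of $\del w$. Let $\mathbf e=(\ell\otimes\ell,0,0)$. For a value $z$ of $w$ and a value $T$ of $\del w$, put
\[
|z|_\flat=\inf_{\lambda\in\RR}|z-\lambda\mathbf e|,\qquad|T|_\flat=\inf_{\lambda\in\RR}|T-\lambda\,\ell\otimes\mathbf e| .
\]
These seminorms dominate the $a$- and $\psi$-components.

\begin{lemma}\label{lem-null}
We have $\df(T)\lesssim|T|_\flat$ and $|(\del h)_{LL}|\lesssim\df(\del w)$. Moreover
\begin{align}
|\Qc(T,T')|_\flat&\lesssim\df(T)|T'|+|T|\,\df(T'),\label{null1}\\
|\Qc(T,T')|&\lesssim\df(T)|T'|+|T|\,\df(T')+|T|_\flat|T'|_\flat,\label{null2}\\
|B(\ell\otimes\ell\otimes\ell,\del W)|&\lesssim|\delb W| .\label{null3}
\end{align}
\end{lemma}
\begin{proof}
The kernel of $\df$ consists of the tensors $\ell\otimes(p,b,c)$ with $\ell^\mu p_{\mu\nu}=\frac12\ell_\nu\tr p$ and $\ell^\mu b_\mu=0$. It contains $\ell\otimes\mathbf e$, and $p_{LL}=0$ on it. The distance from $T$ to this kernel is comparable to $\df(T)$, uniformly in $\hat x$ by rotation invariance. This gives the first two claims.

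For two elements of the kernel, substitution gives
\[
\Qc(T,T')=\big(\tfrac14\tr p\,\tr p'-\tfrac12p^{\alpha\beta}p'_{\alpha\beta}-2b^\alpha\cdot b'_\alpha-2c\cdot c'\big)\,\mathbf e .
\]
The coefficient vanishes if $T$ or $T'$ is $\ell\otimes\mathbf e$. Projecting general $T,T'$ orthogonally onto the kernel yields \eqref{null1} and \eqref{null2}. Finally, $B(\ell\otimes\ell\otimes\ell,\del W)_\nu=\ell_\nu L^\beta LW_\beta$.
\end{proof}

\subsection{Initial data and main statement}
A data set on $\{t=1\}$ consists of a Riemannian metric $\bar g$, a second fundamental form $\bar k$, a connection $\bar A$, an electric field $\bar E=F(\mathbf n,\cdot)$, and the fields $\bar\phi$ and $\bar\pi=D_{\mathbf n}\phi$, subject to the Einstein and Gauss constraints. Here $\mathbf n$ is the future unit normal.

Fix a smooth function $\chi$ which vanishes on $(-\infty,\frac14]$ and equals $1$ on $[\frac12,\infty)$. For a mass $m\in\RR$ and a charge $q\in\hf$, write
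\[
\bar g_{ij}=\Big(1+\frac{2m\chi(r)}r\Big)\delta_{ij}+\bar g^1_{ij},\qquad\bar E^{\hf}_i=\chi(r)\frac{q\,x_i}{r^3}+\bar E^1_i .
\]
Given $\kappa$ and $N$, the size of the data is
\begin{equation}\label{data}
\begin{aligned}
\vep_0={}&|m|+|q|+\sum_{i\leq N+1}\|\la x\ra^{\kappa-1+i}\del_x^i(\bar g^1,\bar A^\hf)\|_{L^2}+\sum_{i\leq N}\|\la x\ra^{\kappa+i}\del_x^i(\bar k,\bar E^1)\|_{L^2}\\
&+\|\la x\ra^{N+2}(\bar A^\mf,\bar\phi-\phi_0)\|_{H^{N+1}}+\|\la x\ra^{N+2}(\bar E^\mf,\bar\pi)\|_{H^N}.
\end{aligned}
\end{equation}
At $t=1$ we choose $g_{00}=-1+2m\chi(r)/r$, $g_{0i}=0$ and $A_0=q\chi(r)/r$. The derivatives $\del_tg_{0\mu}$ and $\del_tA_0$ are then determined by \eqref{gauge}.

\begin{theorem}[Main result, precise version]\label{main}
Let $\kappa\in(1,\frac32)$. There is an integer $N$ with the following property. For every admissible vacuum and every $\delta>0$ there are $\bar\vep,C>0$ such that each smooth data set with $\vep_0\leq\bar\vep$ gives a smooth solution of \eqref{EYMH}, \eqref{gauge} on $[1,\infty)\times\RR^3$. This solution is future causally geodesically complete, and
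\begin{equation}\label{decay}
|h|\leq C\vep_0\tau^{-1+\delta},\qquad|a|+|\psi|\leq C\vep_0\tau^{-1},\qquad|v|+|\del v|\leq C\vep_0\tau^{-3/2}.
\end{equation}
In particular $\operatorname{dist}(\phi,\Vc)\leq C\vep_0\tau^{-3/2}$.
\end{theorem}

The same holds towards the past. For the proof we split off the tails of the mass and the charge:
\[
w=w^0+w^1,\qquad w^0=(h^0,a^0,0)=\chi(r/t)\,r^{-1}\big(2m\,\delta_{\mu\nu},\ q\,dt,\ 0\big).
\]
A direct computation shows that $\Box w^0$ and $\beta(\del w^0)$ vanish for $r\geq t/2$.

\section{Examples}
\subsection{A massive charged scalar}
Let $G=U(1)$ act on $\mathbb C$, let $U=\frac12\mu^2|\phi|^2$ with $\mu>0$, and let $\phi_0=0$. Then $\hf=\gf$ and $\Nc=0$. This is the massive Einstein--Maxwell--Klein--Gordon system.

\subsection{The electroweak model}
Let $G=SU(2)\times U(1)$ act on $\mathbb C^2$, with $U=\lambda(|\phi|^2-1)^2$ and $\lambda>0$. Then $\Vc$ is one orbit and $\hf$ is one-dimensional. The field $a$ is the photon, and $v$ contains the $W^\pm$, $Z$ and Higgs bosons. The abelian Higgs model is similar, with $\hf=0$.

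\subsection{An adjoint Higgs field}
Let any compact group $G$ act on $\gf$, let $U=\lambda(|\phi|^2-1)^2$ with $\lambda\geq0$, and let $\phi_0$ be a regular unit vector. Then $\hf$ is a Cartan subalgebra and $\Nc\subset\hf$, so $\phi_0$ is admissible. In general $\Nc\neq0$, and the masses vary with $\psi$. The case $G=SU(2)$ is the Georgi--Glashow model.

\part{Linear estimates below a Euclidean-hyperboloidal slice}
\section{Domains and vector fields}
\subsection{Basic notation}
For $\sigma\geq30$ let
\[
\Omega_\sigma=\Big\{1\leq t\leq\min\big(\sqrt{\sigma^2+r^2},\ \tfrac12(\sigma^2+1)\big)\Big\},\qquad\Sigma_t=\{x:(t,x)\in\Omega_\sigma\}.
\]
The upper boundary is a hyperboloid for $t-r\geq1$ and is flat elsewhere. We do not need to smooth the corner. Each $\Sigma_t$ is $\RR^3$ or the complement of a ball.

The letter $Z$ denotes the Lie derivative along a translation $\del_\mu$ or a Lorentz field $Z_{\mu\nu}=x_\mu\del_\nu-x_\nu\del_\mu$. It commutes with the gradient $\del$ and with contractions. For a product $Z^I$, the order $|I|$ is the number of factors and the rank $\rk I$ is the number of Lorentz factors. If $Z^I$ contains a translation, it is a combination of operators $\del_\mu Z^J$ with $|J|<|I|$ and $\rk J\leq\rk I$. We write $|Z^{\leq j}f|=\sum_{|I|\leq j}|Z^If|$. By homogeneity,
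\begin{equation}\label{w0}
|\del^jZ^Iw^0|\lesssim\vep_0\tau^{-1-j}.
\end{equation}

\subsection{Differential identities}
\begin{lemma}
For any tensor $f$ and any symmetric two-tensor $P$,
\begin{gather}
|\delb f|\lesssim\tau^{-1}\big(|Z^{\leq1}f|+\rho|\del f|\big),\qquad
|P^{\alpha\beta}\del_\alpha\del_\beta f-P_{LL}\del_t^2f|\lesssim|P||\delb\del f|,\label{good}\\
\rho|\del^2f|\lesssim\tau|\Box f|+|\del Z^{\leq1}f|,\qquad|\Box f|\lesssim\tau^{-1}\rho\,|Z^{\leq2}f|.\label{hess}
\end{gather}
\end{lemma}
\begin{proof}
The first bound is trivial for $r\geq2t$. Elsewhere it follows from $t\delb_i=(t\del_i+x_i\del_t)+(t-r)\hat x_i\del_t$. The second follows from $\del=\ell\,\del_t+O(\delb)$. For \eqref{hess}, we use twice the relation $x_\lambda\del_\mu=x_\mu\del_\lambda+Z_{\lambda\mu}$ and get
\[
(r^2-t^2)\del_\mu\del_\nu f=x_\mu x_\nu\Box f+O(\tau|\del Z^{\leq1}f|).
\]
For the last inequality take $\mu=\nu$ with $|x_\mu|\simeq\tau$.
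\end{proof}

In the region $\mathcal I=\{t-r\geq t^{1/2}\}$ let $s=\sqrt{t^2-r^2}$, and let a prime denote $d/ds$ along the rays from the origin. The functions $\gamma=t/s$ and $s_\mu=\del_\mu s$ are constant on rays. We have $|s_\mu|\leq\gamma$ and $s^2\simeq t\rho$, so that $\gamma/s\simeq\rho^{-1}$.

\begin{lemma}\label{lem-ray}
In $\mathcal I$, with $V=t^{3/2}f$,
\begin{align}
\del_\mu f&=s_\mu f'+O(\rho^{-1}|Z^{\leq1}f|)=t^{-3/2}s_\mu V'+O(\rho^{-1}|Z^{\leq1}f|),\label{ray1}\\
\del_\mu\del_\nu f&=t^{-3/2}s_\mu s_\nu V''+O(\rho^{-1}|Z^{\leq2}f|),\qquad
\Box f=-t^{-3/2}V''+O(s^{-2}|Z^{\leq2}f|).\label{ray2}
\end{align}
\end{lemma}
\begin{proof}
The identity $\del_\mu f=s_\mu f'+s^{-2}x^\nu Z_{\mu\nu}f$, applied to components, gives \eqref{ray1}. Its case $\mu=0$ also gives $\gamma|f'|\lesssim|Z^{\leq1}f|$. Applying the identity twice and using this bound gives the first part of \eqref{ray2}. The second part follows from $\Box=-\del_s^2-3s^{-1}\del_s+s^{-2}\Delta_{\mathbb H^3}$, since $\Delta_{\mathbb H^3}$ is a constant combination of the squares $Z_{\mu\nu}^2$.
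\end{proof}

\subsection{Interpolation on the Poincar\'e group}
\begin{lemma}\label{lem-interp}
Let $n<n_1<n_2$ and $\vartheta=(n_1-n)/(n_2-n)$. Let $p=(t,x)\in\Omega_\sigma$ satisfy $t-r\geq10$, and let $\mathcal U=\{(t',x')\in\Omega_\sigma:t/4\leq t'\leq2t,\ r'\leq t'+2\}$. Then, uniformly in $p$ and $\sigma$,
\[
|Z^{\leq n_1}f|(p)\lesssim\big(\sup_{\mathcal U}|Z^{\leq n}f|\big)^{1-\vartheta}\big(\sup_{\mathcal U}|Z^{\leq n_2}f|\big)^{\vartheta}.
\]
\end{lemma}
\begin{proof}
Consider the maps $y\mapsto\mathsf Ly-b$, where $\mathsf L$ lies in a small closed ball around the identity of the Lorentz group and $b=(b^0,\vec b)$ satisfies $|\vec b|\leq b^0\leq1$. They form a fixed compact Lipschitz domain $\mathcal K$ in the Poincar\'e group, and $\mathcal K$ contains the identity.

We claim that $\mathcal Kp\subset\mathcal U$. If the ball is small, the time coordinate of $\mathsf Lp$ lies in $[t/2,2t]$. The point $\mathsf Lp$ lies on the same hyperboloid as $p$, and $\mathsf Lp-b$ lies in its causal past. Also $10t\leq t^2-r^2\leq\sigma^2$, so $2t\leq\sigma^2/2$. This proves the claim.

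For a component of $f$, put $\tilde f(\mathsf k)=f(\mathsf kp)$ on $\mathcal K$. The right-invariant vector fields form a frame, and they act on $\tilde f$ as the Poincar\'e fields act on $f$. Hence the $C^j(\mathcal K)$ norms of these functions are together comparable to $\sup_{\mathcal Kp}|Z^{\leq j}f|$. We conclude by the classical inequality $\|\tilde f\|_{C^{n_1}}\lesssim\|\tilde f\|_{C^n}^{1-\vartheta}\|\tilde f\|_{C^{n_2}}^\vartheta$ on $\mathcal K$.
\end{proof}

\section{Energy estimate}
\subsection{Weight functions}
Let $\varpi=\rho^{2\kappa}$ for $r\geq t$ and $\varpi=\rho^{-1/3}$ for $r\leq t$. We use the weights
\[
\omega_w=1+\varpi,\qquad\omega_v=t^{-2/3}\varpi .
\]
For either of them we write $\dot\omega=\del_r\omega>0$ and $\|f\|_\omega=\|\omega^{1/2}f\|_{L^2(\Sigma_t)}$. Then
\begin{equation}\label{weights}
\rho\,\dot\omega\lesssim\omega\lesssim\rho^{4/3}\dot\omega,\qquad\dot\omega_w=t^{2/3}\dot\omega_v,\qquad
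\frac{\omega_v}{\omega_w}\simeq\begin{cases}t^{-2/3},&r\geq t,\\ t^{-2/3}\rho^{-1/3},&r\leq t.\end{cases}
\end{equation}
In particular $\omega_w\lesssim t\,\omega_v$. The following Hardy inequality is of the type used in \cite{LR}.

\begin{lemma}\label{lem-hardy}
If $f$ vanishes at spatial infinity and $\mu\in\{\omega_w,\dot\omega_w\}$, then $\|f/\rho\|_\mu\lesssim\|\del_rf\|_\mu$.
\end{lemma}
\begin{proof}
We have $\mu\simeq\rho^{b_1}$ for $r\geq t$ and $\mu\simeq\rho^{-b_2}$ for $r\leq t$, with $b_1>1$ and $b_2\geq0$. Let $\tilde\mu$ equal $\rho^{b_1-1}$ and $\rho^{-b_2-1}$ in these two regions. It is continuous, and $\del_r(r^2\tilde\mu)\gtrsim r^2\mu/\rho^2$. Multiply by $|f|^2$ and integrate by parts in $r$. The term at the inner radius has the favourable sign, and the Cauchy--Schwarz inequality concludes.
\end{proof}

\subsection{The weighted estimate}
\begin{proposition}\label{prop-energy}
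Suppose that in $\Omega_\sigma$, with $\vep$ small,
\begin{equation}\label{Hcond}
|H|\lesssim\vep t^{-1/2},\qquad|H_{LL}|\lesssim\vep\rho/t,\qquad\del H=\lambda\,\ell\otimes L\otimes L+O(\vep/t),\qquad|\lambda|\lesssim\vep\rho^{-4/3}.
\end{equation}
Then the upper boundary of $\Omega_\sigma$ is spacelike. Let $\bM_0\geq0$ be a constant symmetric matrix, let $g^{\alpha\beta}\del_\alpha\del_\beta f-\bM_0f=\mathcal F$, and let $\omega\in\{\omega_w,\omega_v\}$. There is an energy $E\simeq\|\del f\|_\omega^2+\|\bM_0^{1/2}f\|_\omega^2$ such that, for some $c_0>0$,
\[
\frac{dE}{dt}+c_0\big(\|\delb f\|_{\dot\omega}^2+\|\bM_0^{1/2}f\|_{\dot\omega}^2\big)\lesssim\vep t^{-1}E+E^{1/2}\|\mathcal F\|_\omega .
\]
\end{proposition}
\begin{proof}
Put
\[
J^\alpha=-2g^{\alpha\beta}\del_\beta f\cdot\del_tf+\delta^\alpha_0\big(g^{\mu\nu}\del_\mu f\cdot\del_\nu f+\bM_0f\cdot f\big),\qquad E=\int_{\Sigma_t}\omega J^0dx .
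\]
By \eqref{Hcond},
\begin{align*}
\del_\alpha J^\alpha&=-2\mathcal F\cdot\del_tf-2\del_\alpha H^{\alpha\beta}\del_\beta f\cdot\del_tf+\del_tH^{\mu\nu}\del_\mu f\cdot\del_\nu f\\
&=-2\mathcal F\cdot\del_tf+O(\vep t^{-1}|\del f|^2+\vep\rho^{-4/3}|\delb f|^2).
\end{align*}

Let $\mathsf n=dt-\varsigma\,dr$ with $0\leq\varsigma\leq1$. When $H=0$,
\[
J^\alpha\mathsf n_\alpha=\varsigma|\delb f|^2+(1-\varsigma)|\del f|^2+\bM_0f\cdot f .
\]
The contribution of $H$ is $O\big((|H_{LL}|+(1-\varsigma)|H|)|\del f|^2+|H||\delb f||\del f|\big)$. Therefore
\begin{equation}\label{flux}
J^\alpha\mathsf n_\alpha\geq c\big(|\delb f|^2+(1-\varsigma)|\del f|^2+\bM_0f\cdot f\big)-C\vep\rho t^{-1}|\del f|^2 .
\end{equation}

The conormal of the hyperboloid has $1-\varsigma=(t-r)/t\geq\rho/(2t)$. So the flux through the hyperboloid is non-negative, and in the same way $g^{-1}(\mathsf n,\mathsf n)<0$ there. Finally, $J^\alpha\del_\alpha\omega\leq-\dot\omega J^\alpha\ell_\alpha$, because $t^{-2/3}$ decreases. We integrate $\del_\alpha(\omega J^\alpha)$ over $\Sigma_t$, and use \eqref{flux} with $\varsigma=1$ together with \eqref{weights}.
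\end{proof}

\section{Decay estimate for the corrected wave operator}
The mass bends the light cones. We account for this by setting
\[
t^*=t-1-2m\log t,\qquad u=t^*-r,\qquad\Box^*=-\del_{t^*}^2+\Delta .
\]
Then $\la u\ra$ and $\rho$ are comparable up to a factor $\log(2t)$, and
\begin{equation}\label{boxstar}
\Box^*f=\Box f-4mt^{-1}\del_t^2f+O\big(|m|t^{-2}(|\del f|+|\del^2f|)\big).
\end{equation}
The hyperboloid in the boundary of $\Omega_\sigma$ has slope at most $1-1/t$. Hence, for small $m$, the backward cones of $\Box^*$ with vertex in $\Omega_\sigma$ stay in $\Omega_\sigma$.

\begin{lemma}\label{lem-kirch}
Let $f$ be supported in $\{r\leq3t\}$, with $|f|+|\del f|\leq1$ at $t=1$. Let $0\leq\lambda\leq\frac12$ and $\nu>0$. Suppose that in $\Omega_\sigma$
\[
|\Box^*f|\leq t^{-3+\lambda}\mathbf 1_{u\geq0}+t^{-9/4-\nu}\la u\ra^{-3/4}+\lambda\,t^{-2+\lambda}\la u\ra^{-4/3}.
\]
Then $|f|\lesssim t^{-1+\lambda}$ in $\Omega_\sigma$.
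\end{lemma}
\begin{proof}
The data have compact support and contribute $O(t^{-1})$. The fundamental solution is positive, so we may replace the source by a radial majorant $\Psi$. In the variables $y=t^*+r$ and $u$, with $1+y\simeq t$, the radial Duhamel formula bounds its contribution by
\[
\frac Cr\int_{|u|}^{t^*+r}\int_{-y}^{u}y\,\Psi(y,u')\,du'dy .
\]
For the three terms, the inner integral is bounded by a constant times
\[
\max(u,0)(1+y)^{-2+\lambda},\qquad(1+y)^{-1-\nu},\qquad\lambda(1+y)^{-1+\lambda}.
\]
If $r\geq t/10$, the integrals in $y$ are $O(t^\lambda)$. Otherwise $1+y\simeq t$ on the interval of integration, whose length is at most $2r$.
\end{proof}

\part{Proof of global stability}
\section{Bootstrap assumptions and rough decay}
\subsection{Bootstrap assumptions}
We first fix $\theta>0$, small in terms of $\kappa$. We then fix $n$ and $N$, and decrease $\delta$ if necessary, so that
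\begin{equation}\label{param}
N=2n-4,\qquad\vartheta:=\frac{10}{n-6}\leq\frac\theta8,\qquad(N+1)\delta\leq\frac\theta2 .
\end{equation}
Let $\vep=C_1\vep_0$. The constant $C_1$ will be chosen large, and then $\vep_0$ small. Implicit constants do not depend on $C_1$, $\vep_0$ or $\sigma$. Define
\begin{align*}
\Ec(t)^2&=\vep_0^2+\sum_{|I|\leq N}t^{-2\delta\rk I}\big(\|\del Z^Iw^1\|_{\omega_w}^2+\|\del Z^Iv\|_{\omega_v}^2+\|Z^Iv\|_{\omega_v}^2\big),\\
\Gc(t)^2&=\sum_{|I|\leq N}t^{-2\delta\rk I}\big(\|\delb Z^Iw^1\|_{\dot\omega_w}^2+\|\delb Z^Iv\|_{\dot\omega_v}^2+\|Z^Iv\|_{\dot\omega_v}^2\big).
\end{align*}

We have $\Ec(1)\lesssim\vep_0$. To see this, express the time derivatives at $t=1$ through \eqref{gauge}, \eqref{W} and \eqref{V}, and use \eqref{data}. The terms involving only $w^0$ contribute $O(\vep_0\la x\ra^{-2-j})$ to $\del^jw^1$. This is square integrable with the weight $\la x\ra^{\kappa-1+j}$ because $\kappa<\frac32$. Every term of \eqref{V} contains $v$ or $\psi$, whose data carry the weight $\la x\ra^{N+2}$.

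We assume that the solution exists in $\Omega_\sigma$ and satisfies there
\begin{gather}
\Ec(t)\leq\vep t^\delta,\label{B1}\\
|Z^{\leq n+10}w|\leq\vep t^{-1+\theta},\qquad|Z^{\leq n+10}v|\leq\vep t^{-3/2+\theta}\qquad\text{for }t-r\geq10.\label{B2}
\end{gather}
Our purpose is to prove the same bounds with $\vep/2$ in place of $\vep$.

We write $X\prec Y$ if $|X|\lesssim\vep t^{C_*\theta}Y$, where $C_*$ is an \emph{absolute} constant. In a product of many factors, we use the decay of at most three and bound the others by $1$. Thus $C_*$ never depends on $n$. We choose $\theta$ so that all the exponents $C_*\theta$ that occur are at most $(\kappa-1)/100$.

\subsection{Sobolev decay in the exterior}
\begin{lemma}\label{lem-ext}
For $t-r\leq10$ and $|I|\leq N-7$,
\begin{gather}
\del Z^Iw^1\prec\tau^{-1}\rho^{-\kappa},\qquad Z^Iw^1\prec\tau^{-1}\rho^{-1/2},\qquad\int_r^\infty|\delb Z^Iw^1|\,dr'\prec\tau^{-3/2},\label{extw}\\
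Z^Iv\prec\min\big(t^{1/3}\tau^{-1}\rho^{-\kappa},\ \tau^{-5/3}\big).\label{extv}
\end{gather}
In particular,
\begin{equation}\label{extv2}
\rho\,|Z^Iv|\lesssim\vep t^{-2/3}.
\end{equation}
\end{lemma}
\begin{proof}
If $r\leq1$, then $t\leq11$ and the usual Sobolev inequality applies. So we may assume $r\simeq\tau$. By \eqref{B1}, \eqref{param} and the Sobolev inequality on spheres,
\[
\sup_{\hat x}\int_r^\infty\rho^{2\kappa}\big(|\del Z^Iw^1|^2+t^{-2/3}|Z^Iv|^2\big)r'^2dr'\lesssim\vep^2t^\theta,\qquad|I|\leq N-2 .
\]
The Sobolev inequality on $[r,r+1]$ gives the first bounds in \eqref{extw} and \eqref{extv}. Integration from infinity and the Cauchy--Schwarz inequality give the second bound in \eqref{extw}. The third follows from \eqref{good}: we use the second bound for $\tau^{-1}|Z^{\leq1}Z^Iw^1|$, and the Cauchy--Schwarz inequality for $\tau^{-1}\rho|\del Z^Iw^1|$.

By \eqref{V}, $\bM(0)Z^Iv$ equals $\Box Z^Iv$ plus terms that are at least quadratic. By \eqref{hess}, $\Box Z^Iv\prec\tau^{-5/3}$. The nonlinear terms with a factor $w$ obey the same bound, and the others are $\prec\tau^{-4/3}$. Hence $Z^Iv\prec\tau^{-4/3}$. Repeating the argument with this bound gives $\tau^{-5/3}$.

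For \eqref{extv2}, use the first bound in \eqref{extv} and $\kappa>1$ when $\rho\geq t^{1/2}$, and the second bound otherwise.
\end{proof}

\subsection{Rough decay in the whole domain}
\begin{proposition}\label{prop-rough}
In $\Omega_\sigma$, for $|I|\leq n+5$,
\begin{gather}
Z^Iw\prec\tau^{-1},\qquad Z^Iv\prec\tau^{-3/2},\qquad\del Z^Iw\prec\tau^{-1}\rho^{-3/4},\qquad\del^2Z^Iw\prec\tau^{-1}\rho^{-7/4},\label{R1}\\
\df(\del Z^Iw)\prec\tau^{-2}\rho^{1/4},\qquad\delb\del Z^Iw\prec\tau^{-2}\rho^{-3/4},\label{R2}\\
(Z^Ih^1)_{LL}\prec\tau^{-3/2}+\tau^{-2}\rho^{5/4},\label{R3}\\
Z^Iv\prec\tau^{-5/3}\qquad\text{for }t-r\leq t^{1/2}.\label{R4}
\end{gather}
\end{proposition}
\begin{proof}
The first two bounds hold up to order $n+10$ by \eqref{B2}, \eqref{w0} and Lemma \ref{lem-ext}.

Suppose that $\del Z^Iw\prec\tau^{-1}\rho^{-\mu}$ for $|I|\leq j$, where $0\leq\mu<1$. This is true for $\mu=0$ and $j=n+9$. For $|I|\leq j-1$, equation \eqref{W} gives $\Box Z^Iw\prec\tau^{-2}\rho^{-\mu}$. By \eqref{hess},
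\begin{equation}\label{step}
\del^2Z^Iw\prec\tau^{-1}\rho^{-1-\mu}.
\end{equation}
Where $t-r\geq10$, we apply the inequality
\[
|\del_tf|\lesssim l^{-1}\sup|f|+l\sup|\del_t^2f|
\]
to $f=Z^Iw$ on the past segment $[t-l,t]\times\{x\}$, with $l=\frac14\rho^{(1+\mu)/2}$. Since $|\del f|\lesssim|\del_tf|+t^{-1}|Z^{\leq1}f|$ there, we obtain $\del Z^Iw\prec\tau^{-1}\rho^{-(1+\mu)/2}$. For $t-r\leq10$ this bound is contained in \eqref{extw} and \eqref{w0}. Two such steps lead from $\mu=0$ to $\mu=\frac34$, and then \eqref{step} completes \eqref{R1}.

The bounds \eqref{R2} follow from \eqref{R1}, \eqref{good} and \eqref{beta}. By \eqref{w0}, both \eqref{R1} and \eqref{R2} hold for $w^0$ and $w^1$ separately.

The components of $L$ do not depend on $r$, so Lemma \ref{lem-null} gives
\begin{equation}\label{hLL}
|\del_r\big((Z^Ih^1)_{LL}\big)|\lesssim\df(\del Z^Iw^1).
\end{equation}
We integrate this from infinity. For $t-r\leq10$ we use \eqref{extw} and $\beta(\del Z^Iw^1)\prec\tau^{-2}\rho^{-3/4}$. Further inside we use \eqref{R2}. This gives \eqref{R3}.

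Finally, for $10\leq t-r\leq t^{1/2}$, \eqref{V} and \eqref{hess} give $Z^Iv\prec\tau^{-5/2}\rho+\tau^{-2}$. Together with \eqref{extv}, this is \eqref{R4}.
\end{proof}

\section{Sharp decay estimates}
\subsection{Objective of this section}
We now remove the loss $t^{C_*\theta}$.

\begin{proposition}\label{prop-sharp}
In $\Omega_\sigma$, for $|I|\leq n$ and $k=\rk I$,
\begin{align}
|Z^Iv|&\lesssim\vep t^{-3/2+k\delta},\label{S1}\\
|Z^I(a,\psi)|+|\del Z^Iw|_\flat&\lesssim\vep t^{-1+k\delta},\label{S2}\\
|Z^Iw|&\lesssim\vep t^{-1+\max(k,1)\delta}.\label{S3}
\end{align}
\end{proposition}

For $r\geq2t$, Lemma \ref{lem-ext} and \eqref{w0} already give $|Z^Iw|\lesssim\vep\tau^{-1}$ and $|Z^Iv|\lesssim\vep\tau^{-3/2}$ for $|I|\leq n+1$. So we work in $\{r\leq3t\}$, where $\tau\simeq t$.

\subsection{The massless components near the light cone}
We write $J<I$ if $|J|<|I|$ and $\rk J<\rk I$. Sums over $I_1+I_2=I$ are those of the Leibniz rule.

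\begin{lemma}
For $r\leq3t$ and $|I|\leq n$,
\begin{align}
|\Box^*Z^Iw|_\flat&\lesssim\frac\vep t\sum_{J<I}|\del_t^2Z^Jw|_\flat+\mathcal S_I+\mathcal R,\label{A1}\\
|\Box^*Z^Iw|&\lesssim\frac\vep t\sum_{J<I}|\del_t^2Z^Jw|+\sum_{I_1+I_2=I}|\del Z^{I_1}w|_\flat|\del Z^{I_2}w|_\flat+\mathcal S_I+\mathcal R,\label{A2}
\end{align}
where $\mathcal S_I=\sum_{I_1+I_2=I}|Z^{I_1}\bv||Z^{I_2}\bv|$ and $\mathcal R\prec t^{-5/2}\rho^{-3/4}$.
\end{lemma}
\begin{proof}
Apply $Z^I$ to \eqref{W}. By \eqref{R1}, the cubic terms and the terms $\bv\,\del w$ belong to $\mathcal R$. The form $\Qc$ is handled by \eqref{null1}, \eqref{null2} and \eqref{R2}.

The quasilinear terms are $(Z^{I_1}h)^{\alpha\beta}\del_\alpha\del_\beta Z^{I_2}w$. By \eqref{good} and \eqref{R1}--\eqref{R3}, they equal $(Z^{I_1}h^0)_{LL}\del_t^2Z^{I_2}w$ modulo $\mathcal R$. There are three cases.
\begin{itemize}
\item If $I_1$ is empty, the coefficient is $4m/t+O(\vep_0\rho t^{-2})$. By \eqref{boxstar}, this term turns $\Box$ into $\Box^*$ modulo $\mathcal R$.
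\item If $I_1$ contains a translation, the coefficient is $O(\vep_0t^{-2})$, and the term belongs to $\mathcal R$.
\item Otherwise $I_2<I$, and the coefficient is a scalar of size $O(\vep_0/t)$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem-wave}
Let $\nu_I=\frac43$ if $Z^I$ contains a translation, and $\nu_I=\frac23$ otherwise. For $|I|\leq n$ and $k=\rk I$,
\begin{equation}\label{wz}
|\del Z^Iw|_\flat\lesssim\frac{\vep\log^k(2t)}{t\,\la u\ra^{\nu_I}},\qquad
|\del Z^Iw|\lesssim\frac{\vep\log^{k+1}(2t)}{t\,\la u\ra^{\nu_I}} .
\end{equation}
\end{lemma}
\begin{proof}
Let $t_u=\max(100,u^2)$. For $t\leq t_u$ we have $t^{C_*\theta}\lesssim\la u\ra^{1/100}$, so \eqref{R1} gives \eqref{wz} without logarithms.

For $t\geq t_u$ we have $r\simeq t$. Put $\Xi_I=(\del_{t^*}-\del_r)(rZ^Iw)$. By \eqref{R1} and \eqref{R2},
\[
r\,\del Z^Iw-\tfrac12\ell\otimes\Xi_I\prec t^{-1}\rho^{1/4}.
\]
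In this region that error is $O(\vep\la u\ra^{-4/3})$, so it suffices to bound $\Xi_I$. We have
\[
(\del_{t^*}+\del_r)\Xi_I=r^{-1}\Delta_{\mathbb S^2}Z^Iw-r\,\Box^*Z^Iw .
\]
We integrate from $t=t_u$, at fixed $u$ and $\hat x$. The seminorm $|\cdot|_\flat$ does not change along these curves. The initial value is $O(\vep\la u\ra^{-\nu_I})$. The angular term, $r\mathcal S_I$ and $r\mathcal R$ are $\prec t^{-2}+t^{-3/2}\rho^{-3/4}$, so their integrals are $O(\vep\la u\ra^{-4/3})$.

If $J<I$, the operator $\del_tZ^J$ has order at most $n$, has rank less than $k$, and contains a translation. By induction on $k$, the first sum in \eqref{A1} therefore contributes
\[
\vep^2\la u\ra^{-4/3}\int_1^t\log^{k-1}(2t')\,\frac{dt'}{t'} .
\]
This sum is absent when $k=0$. The first estimate follows.

We now use that estimate in the second sum of \eqref{A2}, which becomes $O(\vep^2t^{-2}\la u\ra^{-4/3}\log^k(2t))$. A second induction on $k$ gives the other estimate.
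\end{proof}

\subsection{The massive components along rays}
Let $V_I=t^{3/2}Z^Iv$. We introduce the finite quantities
\begin{align*}
X_k&=\max_{|I|\leq n,\ \rk I=k}\ \sup_{\Omega_\sigma}\ t^{1-k\delta}|Z^Iw|,&&1\leq k\leq n,\\
Y_k&=\vep+\max_{|I|\leq n+1,\ \rk I\leq k}\ \sup_{\Omega_\sigma\cap\mathcal I}\ t^{-k\delta}\big(|V_I|+|V_I'|\big),&&0\leq k\leq n.
\end{align*}
By \eqref{R4}, we have $|Z^Iv|\lesssim Y_kt^{-3/2+k\delta}$ in all of $\Omega_\sigma$, for the indices $I$ in the definition of $Y_k$.

\begin{lemma}\label{lem-KG}
For $0\leq k\leq n$ we have $Y_k\lesssim\vep+\sum_{i=1}^kX_iY_{k-i}$.
\end{lemma}
\begin{proof}
Apply $Z^I$ to \eqref{V} and use Lemma \ref{lem-ray}. With $\alpha=-g^{\mu\nu}s_\mu s_\nu$, we obtain in $\mathcal I$
\begin{equation}\label{ODE}
\alpha V_I''-2g^{\mu\nu}s_\mu a_\nu V_I'+\bM(\psi)V_I=t^{3/2}(\mathcal R_1+\mathcal R_2).
\end{equation}
Here $\mathcal R_2$ collects the quadratic commutators $Z^{I_1}w\,\del^{\leq2}Z^{I_2}v$ in which $Z^{I_1}$ consists of $i\geq1$ Lorentz fields and no translation. All the other terms, including the errors of Lemma \ref{lem-ray}, form $\mathcal R_1$.

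By \eqref{R1}, $\mathcal R_1\prec t^{-2}\rho^{-3/4}$, the largest contribution being that of $\psi\,\del\psi$. Since $s^2\simeq t\rho$ and $\rho\geq t^{1/2}$,
\begin{equation}\label{R1b}
s\,t^{3/2}\mathcal R_1\prec\rho^{-1/4}\leq t^{-1/8}.
\end{equation}
In $\mathcal R_2$, the operator $\del Z^{I_2}$ has order at most $n+1$. Applying \eqref{ray1} to $\del Z^{I_2}v$, and \eqref{R1} to the error, we get $|\del^{\leq2}Z^{I_2}v|\lesssim\gamma\,Y_{k-i}\,t^{-3/2+(k-i)\delta}$. Since $s\gamma=t$,
\begin{equation}\label{R2b}
s\,t^{3/2}|\mathcal R_2|\lesssim t^{k\delta}\sum_{i=1}^kX_iY_{k-i}.
\end{equation}

We turn to the coefficients. We have $\alpha-1\prec\gamma^2t^{-1}\simeq\rho^{-1}$, so $\alpha$ is close to $1$. By \eqref{ray1} and \eqref{R1}, $\gamma w'\prec t^{-1}\rho^{-3/4}$. As $s_\mu$ is constant on rays,
\[
s\,(|\alpha'|+|\psi'|)\lesssim s\gamma^2|w'|\prec\rho^{-3/4}\leq t^{-3/8}.
\]
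Let $e=\alpha|V_I'|^2+\bM(\psi)V_I\cdot V_I$. The term of \eqref{ODE} containing $a$ is skew-symmetric, so
\[
|e'|\lesssim(|\alpha'|+|\psi'|)\,e+t^{3/2}(|\mathcal R_1|+|\mathcal R_2|)\,e^{1/2}.
\]

Followed backwards from a point of $\Omega_\sigma\cap\mathcal I$, a ray stays in this set until it meets $\{t-r=t^{1/2}\}$. There $e^{1/2}\lesssim\vep$ by \eqref{R4}. On a ray $ds/s=dt/t$. Gronwall's inequality with \eqref{R1b} and \eqref{R2b} proves the lemma. We have used that $\mathcal R_2=0$ for $k=0$, and that $\int_1^tt'^{k\delta-1}dt'\lesssim t^{k\delta}$ for $k\geq1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-sharp}}
Let $\zeta$ be a smooth function equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. We apply Lemma \ref{lem-kirch} to $f=\zeta(r/t)Z^Iw^1$, where $|I|\leq n$ and $\rk I=k$, with $\nu=(\kappa-1)/4$. The source has the following parts.
\begin{itemize}
\item The commutator with $\zeta$ is supported in $\{2t\leq r\leq3t\}$, and it is $\prec t^{-2-\kappa}$ by \eqref{extw}.
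\item We have $|\Box^*Z^Iw^0|\lesssim\vep_0(t^{-3}\mathbf 1_{r\leq t/2}+t^{-4})$.
\item For $u\leq0$, \eqref{R4} gives $\mathcal S_I\prec t^{-10/3}$. Everywhere, $\mathcal S_I\lesssim t^{-3+k\delta}\sum_{i=0}^kY_iY_{k-i}$.
\item The sums in \eqref{A2} are bounded by Lemma \ref{lem-wave}.
\end{itemize}
Altogether,
\[
|\Box^*f|\lesssim\Big(\vep+\sum_{i=0}^kY_iY_{k-i}\Big)t^{-3+k\delta}\mathbf 1_{u\geq0}+\vep t^{-9/4-\nu}\la u\ra^{-3/4}+\vep t^{-2}\log^k(2t)\la u\ra^{-4/3}.
\]
When $k=0$, the last term is absent for the components $a$ and $\psi$, by \eqref{A1}.

Lemma \ref{lem-KG} gives $Y_0\lesssim\vep$. For $k=0$ we apply Lemma \ref{lem-kirch} with $\lambda=0$ to $(a,\psi)$, and with $\lambda=\delta$ to $h$. For $k\geq1$ we apply it with $\lambda=k\delta$ and get
\[
X_k\lesssim\vep+\sum_{i=0}^kY_iY_{k-i}.
\]
Suppose that $X_i,Y_i\lesssim\vep$ for $i<k$. This inequality and Lemma \ref{lem-KG} then give $X_k+Y_k\lesssim\vep+\vep(X_k+Y_k)$. Hence $X_k+Y_k\lesssim\vep$ for small $\vep$. By induction we obtain \eqref{S1}, \eqref{S3} and the first part of \eqref{S2}. The second part of \eqref{S2} is contained in \eqref{wz}.\qed

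\section{Improved energy estimate}
\subsection{Objective and preparations}
\begin{proposition}\label{prop-top}
Under \eqref{B1} and \eqref{B2}, we have $\Ec(t)\lesssim\vep_0t^{C\vep}$.
\end{proposition}

By \eqref{S2} and \eqref{R1}, for $|J|\leq n$,
\begin{equation}\label{split}
\del Z^Jh=\lambda\,\ell\otimes\ell\otimes\ell+O(\vep t^{-1+\delta\rk J}),\qquad\lambda\prec\tau^{-1}\rho^{-3/4}.
\end{equation}
With \eqref{R1} and \eqref{R3}, this shows that \eqref{Hcond} holds. By \eqref{weights}, for either weight,
\begin{equation}\label{ghost}
\|\lambda f\|_\omega\lesssim\vep t^{-9/10}\|f\|_{\dot\omega}\qquad\text{whenever }\lambda\prec\tau^{-1}\rho^{-3/4}.
\end{equation}

Fix $|I|\leq N$ with $\rk I=k$, and define $\mathcal F_w$ and $\mathcal F_v$ by
\[
g^{\alpha\beta}\del_\alpha\del_\beta Z^Iw^1=\mathcal F_w-Z^I\Box w^0,\qquad g^{\alpha\beta}\del_\alpha\del_\beta Z^Iv-\bM(0)Z^Iv=\mathcal F_v .
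\]
We expand these sources by the Leibniz rule, writing $w=w^0+w^1$. Each term is a bounded function times a product of at least two derivatives of $w^0$, $w^1$ and $v$. The ranks of the factors add up to at most $k$.

Among the factors coming from $w^1$ and $v$, we select one that receives the most fields of $Z^I$, and call it the \emph{top factor}. It has the form $Z^Jw^1$, $\del Z^Jw^1$ or $Z^J\bv$ with $|J|\leq N$. By Lemma \ref{lem-hardy},
\begin{equation}\label{top}
\|Z^Jw^1/\rho\|_{\omega_w}+\|\del Z^Jw^1\|_{\omega_w}+\|Z^J\bv\|_{\omega_v}\lesssim t^{\delta\rk J}\Ec .
\end{equation}
Every other factor comes from $w^0$ or has order at most $N/2+2=n$. It therefore obeys \eqref{R1}, \eqref{R2}, \eqref{S1}--\eqref{S3} and \eqref{split}. These bounds hold for $w^0$ and $w^1$ separately, by \eqref{w0}.

\begin{lemma}\label{lem-defect}
For $|J|\leq N$,
\[
\|\df(\del Z^Jw^1)\|_{\dot\omega_w}+\|(Z^Jh^1)_{LL}/\rho\|_{\dot\omega_w}\lesssim t^{\delta\rk J}\big(\Gc+t^{-1/2}\Ec\big).
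\]
\end{lemma}
\begin{proof}
The derivatives $\delb Z^Jw^1$ are part of $\Gc$. By \eqref{beta},
\[
\beta(\del Z^Jw^1)=-Z^J\beta(\del w^0)+Z^J\Oc(w\,\del w).
\]
The terms without a top factor are $O(\vep_0t^{-2}\mathbf 1_{r\leq t/2}+\vep_0\tau^{-3})$, and their norm is $O(\vep_0t^{-1/2})$. In the others, $\del Z^{J'}w^1$ or $Z^{J'}w^1/\rho$ is multiplied by a function $\prec t^{-3/4}$, and we use \eqref{top}. The bound for $(Z^Jh^1)_{LL}$ follows from \eqref{hLL} and Lemma \ref{lem-hardy}.
\end{proof}

\subsection{Bounds on the source terms}
\begin{lemma}\label{lem-source}
We have $\|\mathcal F_w\|_{\omega_w}+\|\mathcal F_v\|_{\omega_v}\lesssim\vep t^{k\delta}\big(t^{-1}\Ec+t^{-1/2}\Gc\big)$.
\end{lemma}
\begin{proof}
\emph{Terms without a top factor.} These occur only in $\mathcal F_w$, and they carry two derivatives. They are $O(\vep_0^2\tau^{-4})$, and $\|\tau^{-4}\|_{\omega_w}\lesssim t^{\kappa-5/2}\leq t^{-1}$.

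\emph{Terms with at least three factors.} If the top factor is $\del Z^Jw^1$ or $Z^J\bv$, the product of the other factors is $\prec\tau^{-2}$. A change of weight costs at most $t^{1/2}$. If the top factor is an undifferentiated $Z^Jw^1$, one of the other factors is a derivative of $w$ or comes from $v$. Their product is then
\[
\prec\tau^{-1}\big(\tau^{-1}\rho^{-3/4}+\tau^{-3/2}\big)\lesssim t^{-3/2}\rho^{-1}.
\]
In both cases \eqref{top} suffices. It remains to treat the quadratic terms. We denote by $k_1$ the rank of the factor which is not the top one.

\emph{Quadratic terms of $\mathcal F_w$.}

(a) For $\bv\,\bv$, use \eqref{S1}, \eqref{top} and $\omega_w\lesssim t\,\omega_v$.

(b) Consider $v\,\del w$ and $\Qc_0(\del\psi,\del\xi)$. If the top factor comes from $w^1$, the other factor is $\prec t^{-3/2}$. If it comes from $v$, then \eqref{R1}, \eqref{R2} and the null structure of $\Qc_0$ bound the term by
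\[
\lambda\big(|Z^Jv|+|\delb Z^Jv|\big)+\lambda'|\del Z^Jv|,\qquad\lambda\prec\tau^{-1}\rho^{-3/4},\quad\lambda'\prec t^{-7/4}.
\]
For the first part, \eqref{ghost} and $\dot\omega_w=t^{2/3}\dot\omega_v$ give $\vep t^{-9/10+1/3+k\delta}\Gc$. For the second part we use $\omega_w\lesssim t\,\omega_v$.

(c) Consider $\Qc(T,T')$, with $T'=\del Z^Jw^1$ the top factor. Lemma \ref{lem-null} bounds it by $|T|_\flat|T'|+|T|\,\df(T')$. We use \eqref{S2} for the first product, and \eqref{ghost} with Lemma \ref{lem-defect} for the second.

(d) Consider $(Z^{I_1}h)^{\alpha\beta}\del_\alpha\del_\beta Z^{I_2}w^1$, with the second factor on top. Then $I_1$ is not empty and $|I_2|\leq N-1$. If $k_1\geq1$, we use \eqref{S3}. If $k_1=0$, then $Z^{I_1}$ consists of translations. By \eqref{split}, the term is bounded by
\[
\vep t^{-1}|\del^2Z^{I_2}w^1|+|\lambda||\delb\del Z^{I_2}w^1|,
\]
and we use \eqref{ghost}.

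(e) Consider $(Z^Jh^1)^{\alpha\beta}\del_\alpha\del_\beta Z^{I_2}w$, with the first factor on top. By \eqref{good}, \eqref{R1} and \eqref{R2}, it is bounded by
\[
\lambda\,|(Z^Jh^1)_{LL}|/\rho+\lambda'|Z^Jh^1|/\rho,
\]
with $\lambda,\lambda'$ as in (b). We use \eqref{ghost}, Lemma \ref{lem-defect} and \eqref{top}.

\emph{Quadratic terms of $\mathcal F_v$.}

(f) If the top factor is $\del Z^Jw^1$, the other factor is $\prec t^{-1}$, and $\omega_v\lesssim t^{-2/3}\omega_w$ suffices.

(g) If the top factor is an undifferentiated $Z^Jw^1$, the other factor $z$ is a derivative of $\psi$ or comes from $v$. By \eqref{top}, it is enough to show that
\[
(\omega_v/\omega_w)^{1/2}\rho\,|z|\lesssim\vep t^{-1+k_1\delta}.
\]
In the first case the left-hand side is $\prec t^{-1/3}\tau^{-1}\rho^{1/4}\lesssim t^{-13/12}$. In the second case we use \eqref{extv2} for $r\geq t$. For $r\leq t$, \eqref{S1} and \eqref{weights} bound the left-hand side by $\vep t^{-1/3}\rho^{5/6}t^{-3/2+k_1\delta}$, which suffices.

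(h) Let the top factor come from $v$. If the other factor comes from $v$, $a$ or $\psi$, we use \eqref{S1} or \eqref{S2}. This includes the long-range terms $a^\mu\del_\mu Z^Iv$ and $\psi\,Z^Iv$. Three types of terms contain $h$. The commutators $Z^{I_1}h\,\del^2Z^{I_2}v$ are treated exactly as in (d). For $B(\del Z^{I_1}h,\del Z^JW)$ we use \eqref{split}, \eqref{null3} and \eqref{ghost}. For $\del Z^{I_1}h\,Z^Jv$ we use \eqref{ghost}, since $\Gc$ controls $Z^Jv$ itself.
\end{proof}

\subsection{Proof of Proposition \ref{prop-top}}
We apply Proposition \ref{prop-energy} to $Z^Iw^1$ with $(\bM_0,\omega)=(0,\omega_w)$, and to $Z^Iv$ with $(\bM(0),\omega_v)$. We multiply by the non-increasing factor $t^{-2\delta\rk I}$, sum over $|I|\leq N$, and add $\vep_0^2$. This defines a quantity $\tilde\Ec^2\simeq\Ec^2$. Since $\|Z^I\Box w^0\|_{\omega_w}\lesssim\vep_0t^{-3/2}$, Lemma \ref{lem-source} gives
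\[
\frac d{dt}\tilde\Ec^2+c_0\Gc^2\lesssim(\vep t^{-1}+t^{-3/2})\Ec^2+\vep t^{-1/2}\Ec\,\Gc .
\]
The last term is at most $\vep t^{-1}\Ec^2+\vep\Gc^2$. We absorb $\vep\Gc^2$ and apply Gronwall's inequality, with $\Ec(1)\lesssim\vep_0$.\qed

\section{Conclusion of the bootstrap}
If $C_1$ is large and $C\vep\leq\delta$, Proposition \ref{prop-top} gives \eqref{B1} with $\vep/2$.

Every point of $\Sigma_t$ lies in a unit half-ball contained in $\Sigma_t$. So Proposition \ref{prop-top}, \eqref{top} and the Sobolev inequality give the crude bound
\begin{equation}\label{crude}
|Z^{\leq N-2}w|+|Z^{\leq N-2}v|\lesssim\vep_0t^2\qquad\text{for }r\leq t+2 .
\end{equation}
Note that it involves $\vep_0$, not $\vep$. By Proposition \ref{prop-sharp} and \eqref{param},
\[
|Z^{\leq n}w|\lesssim\vep t^{-1+\theta/2},\qquad|Z^{\leq n}v|\lesssim\vep t^{-3/2+\theta/2}.
\]
We apply Lemma \ref{lem-interp} with $n_1=n+10$ and $n_2=N-2$. Its exponent is the number $\vartheta$ of \eqref{param}. For $t-r\geq10$ we obtain
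\[
t\,|Z^{\leq n+10}w|+t^{3/2}|Z^{\leq n+10}v|\lesssim\vep^{1-\vartheta}\vep_0^\vartheta\,t^{\theta/2+4\vartheta}\leq C_1^{-\vartheta}\vep\,t^\theta .
\]
The implicit constant does not depend on $C_1$. So for $C_1$ large, \eqref{B2} also holds with $\vep/2$.

For small $\vep_0$, the local theory gives a solution in $\Omega_{30}$ which satisfies \eqref{B1} and \eqref{B2} with $C\vep_0$ in place of $\vep$. As long as these assumptions hold in $\Omega_\sigma$, the solution is bounded in $C^2$, and the upper boundary is spacelike by Proposition \ref{prop-energy}. The solution then extends, with finite weighted norms, to $\Omega_{\sigma'}$ for some $\sigma'>\sigma$. By continuity it exists and satisfies \eqref{B1} and \eqref{B2} for all $\sigma$.

The domains $\Omega_\sigma$ exhaust $\{t\geq1\}$. The bounds \eqref{decay} follow from Proposition \ref{prop-sharp} with $k=0$, and from the bounds for $r\geq2t$ stated after it. Together with the Appendix, this proves Theorem \ref{main}.\qed

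\appendix
\section{Causal geodesic completeness}
Let $\mathsf c$ be an affinely parametrized future-directed causal geodesic. A dot now denotes differentiation along $\mathsf c$. The quantity $\mathsf p=-g(\dot{\mathsf c},\del_t)$ is comparable to $\dot t$ and to $|\dot{\mathsf c}|$, and it satisfies $\dot{\mathsf p}=-\frac12(\del_th)(\dot{\mathsf c},\dot{\mathsf c})$. By \eqref{split},
\[
|\dot{\mathsf p}|/\mathsf p\lesssim\vep\,\dot t/t+|\lambda|\,|\dot t-\dot r|,\qquad\lambda\prec\tau^{-1}\rho^{-3/4}.
\]

Causality implies $\dot t-\dot r\geq-C|h|\,\dot t$. Hence the function $y=t-r+t^{1/10}$ satisfies $\dot y\geq|\dot t-\dot r|$ almost everywhere. Since $\la y\ra\lesssim\min(\tau,\rho\,t^{1/10})$, we have $|\lambda|\lesssim\vep\la y\ra^{-3/2}$. So the last term above has a bounded integral along $\mathsf c$.

It follows that $|\dot{\mathsf c}|\leq C_{\mathsf c}\,t^{C\vep}$, with $C\vep<1$. Therefore $\mathsf c$ and $\dot{\mathsf c}$ remain bounded on bounded intervals of the affine parameter, and $\mathsf c$ is future complete.

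\end{document}
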